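\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}[proposition]{Definition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{cor}{Corollary}
\numberwithin{equation}{section}

\newcommand{\CA}{\mathcal A}
\newcommand{\CG}{\mathcal G}
\newcommand{\CN}{\mathcal N}
\newcommand{\CO}{\mathcal O}
\newcommand{\CP}{\mathcal P}
\newcommand{\CU}{\mathcal U}
\newcommand{\CV}{\mathcal V}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\Diff}{\operatorname{Diff}}

\begin{document}
\title{Generic first bifurcations that are Kupka-Smale}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that along a generic $C^1$ arc of diffeomorphisms, in any dimension, a transitive Anosov system loses hyperbolicity without any bifurcation of periodic orbits. At the first bifurcation the map is Kupka-Smale, is still conjugate to the initial one, and has a dominated splitting. The only obstruction to hyperbolicity is one ergodic measure with a zero Lyapunov exponent, which has full support and zero entropy. The same description holds for an isolated transitive hyperbolic set, unless it stays uniformly hyperbolic up to the bifurcation. For $2\le r\le\infty$ we construct, on every closed manifold of dimension at least three, an open set of $C^r$ arcs whose generic element loses hyperbolicity at a Kupka-Smale diffeomorphism, through a quadratic tangency with a non-periodic leaf.
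\end{abstract}

\section{Introduction}

\subsection{Background}

This paper describes the first bifurcation of a generic $C^1$ arc of diffeomorphisms starting at a transitive Anosov system or, more generally, at an isolated hyperbolic set. It also presents an explicit open set of smooth arcs whose first bifurcation is generically not associated to periodic orbits.

Classical bifurcation theory studies two ways of losing hyperbolicity. Either a periodic orbit becomes non-hyperbolic, or the invariant manifolds of two periodic orbits meet non-transversely. In both cases the bifurcating map is not Kupka-Smale. Newhouse and Palis conjectured that these two mechanisms account for the first bifurcation of a generic arc starting at a Morse-Smale diffeomorphism. This is known when the limit set is still finite at the bifurcation; see \cite{NP,NPT} and the account in \cite{HMS}. For the general theory we refer to \cite{PT,BDV}.

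The same question arises for arcs starting at any hyperbolic system. Cubic tangencies at the boundary of the Anosov diffeomorphisms were found in \cite{BDVu,En}. Bonatti and Viana conjectured that Kupka-Smale diffeomorphisms form a subset of positive probability of the boundary of hyperbolicity (see \cite[Conjecture 3.33]{BDV}). Horita, Muniz and Sabini \cite{HMS} proved this on surfaces by parameter exclusion. Leplaideur and Rios \cite{LR} gave an explicit model, a horseshoe with a cubic tangency along a non-periodic leaf, and asked whether such a tangency can be quadratic for a diffeomorphism of the plane.

These results leave open whether the two periodic mechanisms are nevertheless generic in the sense of Baire. We show that they are not. In the $C^1$ topology they occur only on a meager subset of the whole boundary of the transitive Anosov diffeomorphisms. The generic mechanism there is not a tangency either, periodic or not: it is the vanishing of a Lyapunov exponent of a fully supported measure. The closest earlier result in this direction is that of Jenkinson and Morris \cite{JM}. For a generic $C^1$ expanding map of the circle, they prove that the measure with the smallest exponent is unique, has full support and has zero entropy. Their theorem concerns maps that are still uniformly expanding, whereas we have to control a map on the boundary.

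Two questions are not settled here. One is the conjecture of Newhouse and Palis for Morse-Smale systems, since our arguments need a non-trivial hyperbolic set. The other is the generic first bifurcation of $C^r$ arcs on surfaces, for $r\ge2$.

\subsection{Statement of results}

Let $M$ be a closed connected Riemannian manifold of dimension $d\ge2$. A \emph{$C^r$ arc} is a $C^r$ map $(t,x)\mapsto f_t(x)$ from $[0,1]\times M$ to $M$ such that every $f_t$ is a diffeomorphism. The space of arcs carries the $C^r$ topology. A property is \emph{generic} if it holds on a residual set. Measures are always probabilities.

Fix an open set $U\subset M$, possibly $U=M$, and put $\La(g)=\bigcap_{k\in\Z}g^k(\overline U)$ and $\La_t=\La(f_t)$. Let $\CP_U$ be the open set of $C^1$ arcs such that $\La_t\subset U$ for all $t$, and $\La_0$ is an infinite transitive hyperbolic set. The first bifurcation occurs at
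$$b=\sup\{\tau:\ \La_t\text{ is hyperbolic for all }t\in[0,\tau]\}.$$
We denote by $\La^-\subset\La_b$ the set of accumulation points of $\La_t$ as $t\uparrow b$.

\begin{thmA}
For a generic arc in $\CP_U$, either $\La^-$ is a hyperbolic set of $f_b$, or $\La^-=\La_b$ and the following properties hold.
\begin{enumerate}
\item $f_b|\La_b$ is topologically conjugate to $f_0|\La_0$.
\item $\La_b$ has a dominated splitting $E\oplus F$. Either $E$ is uniformly contracted or $F$ is uniformly expanded.
\item Exactly one ergodic measure on $\La_b$ has a zero Lyapunov exponent. Its support is $\La_b$ and its entropy is zero. Every other ergodic measure has negative exponents along $E$ and positive exponents along $F$.
\item All periodic points in $\La_b$ are hyperbolic, and their stable and unstable manifolds are transverse at every intersection point in $\La_b$.
\end{enumerate}
\end{thmA}

In the first alternative, either there is no bifurcation, or it is caused by new orbits outside $\La^-$. The latter is impossible when $U=M$. Let $\CA\subset\Diff^1(M)$ be the set of transitive Anosov diffeomorphisms.

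\begin{cor}
A generic $C^1$ arc starting in $\CA$ either stays in $\CA$, or first leaves it at a Kupka-Smale diffeomorphism satisfying items 1--4 with $\La_b=M$.

A generic element of the boundary $\partial\CA$ is Kupka-Smale and has exactly one non-hyperbolic ergodic measure, which has full support. An open and dense subset of $\partial\CA$ consists of maps with a dominated splitting.
\end{cor}

For smooth arcs a different mechanism gives an open set of examples.

\begin{thmB}
Let $d\ge3$ and $2\le r\le\infty$. There is a non-empty open set $\CU$ of $C^r$ arcs on $M$, each having a parameter $b\in(0,1)$ such that:
\begin{enumerate}
\item $f_t$ satisfies Axiom A and has no cycles for $t<b$;
\item all periodic points of $f_b$ are hyperbolic, but $f_b$ does not satisfy Axiom A. It has a non-wandering orbit of quadratic tangency between the stable manifold of a fixed point and an unstable leaf of a hyperbolic set.
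\end{enumerate}
For a generic arc in $\CU$, this leaf is not periodic and $f_b$ is Kupka-Smale.
\end{thmB}

In contrast with \cite{HMS}, no parameter is excluded. The proof of Theorem A has two parts. If a periodic orbit is weakly hyperbolic before the bifurcation, a microscopic perturbation around it produces an earlier bifurcation, which we can describe completely. If no such orbit exists for the nearby arcs, then generically $\La^-$ is hyperbolic. This second part uses tools from the stability conjecture. The difficulty is that the weak orbits have to be found \emph{before} the first bifurcation, and not merely for some diffeomorphism close to $f_b$.

Section \ref{sec-arcs} fixes the tools. The two parts of the proof are in Sections \ref{sec-pert} and \ref{sec-unif}, and they are combined in Section \ref{sec-generic}. Section \ref{sec-model} is independent of the others and proves Theorem B.

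\section{The arcs and the tools}\label{sec-arcs}

\subsection{Hyperbolic sets and dominated splittings}

The maximal invariant set of $g$ in a fixed compact set depends upper semicontinuously on $g$ in the $C^0$ topology, and its hyperbolicity is a $C^1$-open condition. Hence $b>0$, and $\La_b$ is not hyperbolic if $b<1$. For $t<b$, the set $\La_t$ is the continuation of $\La_0$. It has the same stable dimension, and there are conjugacies $h_t:\La_t\to\La_0$, continuous in $(t,x)$, with $h_0$ the identity.

A dominated splitting is determined by its dimensions. It passes to limits when its constants are uniform. It persists for nearby invariant sets of nearby maps, and depends continuously on the map and on the point \cite[Appendix B]{BDV}.

We use the cone criterion in the form given by Lewowicz \cite{Le}. A continuous linear cocycle $A$ over a compact invariant set is hyperbolic, with stable dimension $i$, if and only if there is a continuous field $Q$ of non-degenerate quadratic forms with $i$ negative squares such that
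$$Q(Av)>Q(v)\quad\text{for all }v\ne0.$$

\subsection{Three lemmas of Ma\~n\'e and Liao}

A periodic orbit $\gamma$ of $g$ is \emph{$\eps$-stable} if, for all linear maps $A_x:T_xM\to T_{g(x)}M$, $x\in\gamma$, with $\|A_x-D_xg\|\le\eps$, the product over the period has no eigenvalue of modulus one. We write $\mu_\gamma$ for the invariant measure on $\gamma$.

\begin{lemma}[{\cite[Lemma II.3]{Ma1}}]\label{lem-mane}
Given $\eps>0$ and a bound for $\|Dg^{\pm1}\|$, there are $m_0\ge1$, $\lambda<1$ and $C_0>0$ with the following property. If $x$ belongs to an $\eps$-stable orbit of period $\pi\ge m_0$ and $k=\lfloor\pi/m_0\rfloor$, then
$$\|Dg^{m_0}|E^s(x)\|\cdot\|(Dg^{m_0}|E^u(x))^{-1}\|\le\lambda,\qquad
\prod_{j=0}^{k-1}\|Dg^{m_0}|E^s(g^{jm_0}x)\|\le C_0\lambda^k,$$
and the second inequality also holds for $g^{-1}$ and $E^u$.
\end{lemma}

\begin{lemma}[Ergodic closing lemma \cite{Ma1}]\label{lem-closing}
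Let $\mu$ be an invariant measure of $f\in\Diff^1(M)$. For $\mu$-almost every $x$ and every $\delta>0$ there is a diffeomorphism $g$, $\delta$-close to $f$ in the $C^1$ topology and equal to $f$ outside the $\delta$-neighborhood of the orbit of $x$, with a periodic point $y$ of some period $\pi$ such that $d(f^jx,g^jy)\le\delta$ for $0\le j\le\pi$.
\end{lemma}

The next statement is Liao's selecting lemma, with particular constants.

\begin{lemma}[see \cite{We}]\label{lem-liao}
Let $K$ be a compact invariant set of a $C^1$ diffeomorphism $G$ with a non-trivial continuous invariant splitting $E\oplus F$. Put
\begin{equation}\label{eq-psi}
\psi(x)=\log\|DG|E(x)\|,\qquad \psi'(x)=\log\|(DG|F(x))^{-1}\|.
\end{equation}
Assume that $\psi+\psi'\le-8$ and that $E$ is not uniformly contracted. Assume also that every non-empty compact invariant subset of $K$ contains a point $x$ with $\sum_{j<k}\psi(G^jx)\le-3k$ for all $k\ge1$. Then every neighborhood of $K$ contains a hyperbolic periodic orbit, of stable dimension $\dim E$, on which the mean of $\log\|DG|E^s\|$ is at least $-2$.
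\end{lemma}

\subsection{The open sets $\CO_n$}

We fix a distance for the weak$^*$ topology on the space of measures on $M$.

\begin{definition}\label{def-G}
The set $\CG_n$ is the interior of the set of $g\in\Diff^1(M)$ such that $\La(g)$ has a dominated splitting $E\oplus F$ with the following two properties, either for $g$, or for $g^{-1}$ with $E$ and $F$ exchanged.
\begin{enumerate}
\item[(i)] $E$ is uniformly contracted, and all exponents along $F$ of ergodic measures are greater than $-1/n$.
\item[(ii)] Call an ergodic measure on $\La(g)$ \emph{exceptional} if it has a non-positive exponent along $F$. The exceptional measures form a set of diameter less than $1/n$. Each of them gives positive mass to every ball of radius $1/n$ centered in $\La(g)$.
\end{enumerate}
\end{definition}

\begin{definition}\label{def-O}
The set $\CO_n$ is the interior of the set of arcs in $\CP_U$ such that $b<1$, $f_b\in\CG_n$, and there is a continuous map $k:\La_b\to\La_0$ with $k\circ f_b=f_0\circ k$ and the following properties.
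\begin{enumerate}
\item[(iii)] If $t_j\uparrow b$ and $x_j\in\La_{t_j}$ converges to $x$, then $h_{t_j}(x_j)\to k(x)$.
\item[(iv)] The fibers of $k$ have diameter less than $1/n$.
\item[(v)] If $\mu$ is an ergodic measure on $\La_b$ with a zero exponent, then the entropy of $k_*\mu$ is less than $1/n$.
\end{enumerate}
\end{definition}

\section{A microscopic perturbation and its cone fields}\label{sec-pert}

\begin{proposition}\label{prop-pert}
Every arc in $\CP_U$ has a neighborhood on which the following holds, for some constants $K,\eps_0>0$ and all $\eps<\eps_0$ and $n\ge1$. Suppose that, for some $t_1\in(0,b)$, the set $\La_{t_1}$ contains a periodic orbit $\gamma$ which is $\frac1{4n}$-dense in $\La_{t_1}$ and is not $\eps$-stable. Then $(f_t)$ is at distance at most $K\eps$ from $\CO_n$.
\end{proposition}

The proof occupies this section. We deform the derivative along $\gamma$ through a path of cocycles, an idea used in \cite{Go} to control invariant manifolds. Here the path is run through so slowly that we keep control of every orbit. Put $g=f_{t_1}$ and $\gamma=\{x_i\}_{i\in\Z/\pi\Z}$, with $g(x_i)=x_{i+1}$.

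\subsection{The path of cocycles}

Join $(D_{x_i}g)_i$ by a straight segment to an $\eps$-close cocycle that is not hyperbolic. Stop shortly before the first non-hyperbolic point of the segment, at a cocycle with an exponent $\chi$ such that $0<|\chi|<\eps$, and with no exponent closer to zero. We assume $\chi>0$. The other case is symmetric: the signs of all the scalar exponents below are reversed, and $E$ and $F$ are exchanged.

Choose $c\in(0,\eps)$ so that the negative exponents are at most $-2c$ along this segment, and so that $e^{w}Dg$ is hyperbolic on $\La(g)$, with the same splitting as $Dg$, for $|w|\le c$. Let $\eta\in(0,\min(c,1/n))$ be a small number, to be fixed below. Continue the path by multiplying the last cocycle by $e^{-v}$, for $0\le v\le\chi+\eta/2$. We exclude the finitely many values of $\eta$ for which the final cocycle is not hyperbolic.

We obtain a path $A_i(s)$, $s\in[0,1]$, which we parametrize in a $C^1$ way. It starts at $A_i(0)=D_{x_i}g$ and satisfies $\|A_i(s)-A_i(0)\|\le K_0\eps$, where $K_0$ depends only on $\|Dg\|$. The cocycle $A(1)$ is hyperbolic, and its stable dimension is larger than that of $\La_0$.

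The exponents that are initially positive stay at least $-\eta/2$. They are greater than $c$ on some interval $[0,s_0]$. Let $w_1\equiv\eta$, and let $w_2:[0,1]\to[-c,\eta]$ be continuous, with $w_2(0)=-c$ and $w_2=\eta$ on $[s_0,1]$. Then:
\begin{equation}\label{eq-twist}
\begin{array}{c}
\text{for $w\in\{w_1,w_2\}$ and all $s$, the cocycle $e^{w(s)}A(s)$ is hyperbolic,}\\
\text{with the same stable dimension as $\La_0$.}
\end{array}
\end{equation}

\subsection{Definition of the perturbed arc}

Let $\ell(t,x)$ be the distance in $[0,1]\times M$ from $(t,x)$ to $\{t_1\}\times\gamma$. Fix a smooth function $\theta:\R\to[0,1]$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For small $\rho>0$ put
$$\sigma(t,x)=\theta\Big(\frac{\log\ell(t,x)}{\log\rho}\Big).$$
Thus $\sigma=0$ where $\ell\ge\rho$, $\sigma=1$ where $\ell\le\rho^2$, and $\ell\,|\nabla\sigma|=O(1/|\log\rho|)$. In the exponential charts at $x_i$ and $x_{i+1}$, define
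$$f'_t(x)=f_t(x)+\big(A_i(\sigma(t,x))-A_i(0)\big)x,$$
and put $f'_t(x)=f_t(x)$ where $\ell\ge\rho$.

Below, $o(1)$ refers to $\rho\to0$, with all other data fixed. Since $|x|\le\ell$, the terms of the derivative that contain $\nabla\sigma$ are $o(1)$. This applies to the derivative in $t$ as well. Hence $(f'_t)$ is $K\eps$-close to $(f_t)$ for a uniform constant $K$, and belongs to $\CP_U$ if $\eps_0$ is small. Moreover, for $|t-t_1|\le\rho$, the map $f'_t$ is $o(1)$-close to $g$ in the $C^0$ topology, and
\begin{equation}\label{eq-der}
D_xf'_t=A_i(\sigma(t,x))+o(1)\quad\text{if }d(x,x_i)=O(\rho).
\end{equation}
The map $(t,x)\mapsto(t,f'_t(x))$ is bi-Lipschitz, uniformly in $\rho$, and preserves $\{t_1\}\times\gamma$. It therefore changes $\ell$ by a bounded factor, so that
\begin{equation}\label{eq-slow}
\sigma(t,f'_t(x))-\sigma(t,x)=o(1)\quad\text{uniformly in }(t,x).
\end{equation}

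\subsection{The cone fields}

\begin{lemma}\label{lem-cones}
Let $\rho$ be small, $|t-t_1|\le\rho$ and $w\in\{w_1,w_2\}$. For every $\tilde f$ sufficiently $C^1$-close to $f'_t$, the cocycle $e^{w(\sigma(t,x))}D_x\tilde f$ is hyperbolic on $\La(\tilde f)$, with the same stable dimension as $\La_0$.
\end{lemma}

\begin{proof}
Let $Q$ be a field of forms for the hyperbolic cocycle $e^{w(0)}Dg$ on $\La(g)$, extended continuously to a neighborhood. For each $s$, consider the families of forms $Q_i$ on $T_{x_i}M$ such that
\begin{equation}\label{eq-Q}
e^{2w(s)}Q_{i+1}(A_i(s)v)>Q_i(v)\quad\text{for all $i$ and all }v\ne0.
\end{equation}
By \eqref{eq-twist} such families exist. They are negative on the stable space and positive on the unstable space of $e^{w(s)}A(s)$, so they are non-degenerate and have the signature of $Q$. Condition \eqref{eq-Q} is convex in $(Q_i)$ and open in $s$. A partition of unity gives a continuous family of solutions $Q_i(s)$ with $Q_i(0)=Q_{x_i}$.

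Put $Q'_x=Q_x+Q_i(\sigma(t,x))-Q_i(0)$ in the chart at $x_i$, and $Q'_x=Q_x$ elsewhere. For small $\rho$ this is a continuous non-degenerate field with the signature of $Q$. We claim that
$$e^{2w(\sigma(t,x))}\,Q'_{f'_t(x)}(D_xf'_t\,v)>Q'_x(v)\qquad(x\in\La(f'_t),\ v\ne0).$$
The set $\La(f'_t)$ lies in an $o(1)$-neighborhood of $\La(g)$. If $\sigma(t,\cdot)$ vanishes at $x$ and at $f'_t(x)$, then $D_xf'_t=D_xg+o(1)$ and the claim follows from the choice of $Q$. Otherwise $x$ is $O(\rho)$-close to some $x_i$. By \eqref{eq-der} and \eqref{eq-slow}, the claim is then \eqref{eq-Q} with $s=\sigma(t,x)$, up to an error $o(1)|v|^2$. Since \eqref{eq-Q} holds uniformly in $s$, the claim follows. The strict inequality persists for $\tilde f$.
\end{proof}

\subsection{End of the proof of Proposition \ref{prop-pert}}

Let $\tilde f$ be as in Lemma \ref{lem-cones}. The two hyperbolic splittings given by $w_1$ and $w_2$ are dominated for $D\tilde f$ and have the same dimensions. They are therefore one splitting $E\oplus F$. The weight $w_1$ gives property (i) of Definition \ref{def-G}. If $\mu$ is exceptional, the weight $w_2$ gives
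$$0<\int w_2(\sigma(t,x))\,d\mu(x)\le\eta-c\,\mu\{\sigma(t,\cdot)=0\}.$$
So $\mu$ gives mass greater than $1-\eta/c$ to the $\rho$-neighborhood of $\gamma$.

Since $\tilde f$ is $C^0$-close to $g$, each orbit in $\La(\tilde f)$ is shadowed by a unique orbit of $g$ in $\La(g)$. This defines a semiconjugacy $k_{\tilde f}:\La(\tilde f)\to\La(g)$. It is close to the inclusion and is jointly continuous in $\tilde f$ and in the point. It is a homeomorphism when $\tilde f$ is $C^1$-close to $g$.

Choose a neighborhood $\CN$ of $\mu_\gamma$, of diameter less than $1/n$, whose elements give positive mass to all the balls $B(x_i,\frac1{4n})$. We also require the $g$-invariant measures on $\La(g)$ that lie in $\CN$ to have entropy less than $1/n$. This is possible because entropy is upper semicontinuous on a hyperbolic set. As $\eta,\rho\to0$ and $\tilde f\to g$ in the $C^0$ topology, any limit of exceptional measures is $g$-invariant and carried by $\gamma$, hence equal to $\mu_\gamma$. We can thus fix $\eta$, and then $\rho$, so that $\mu$ and $(k_{\tilde f})_*\mu$ belong to $\CN$ for every exceptional $\mu$. We also make $\La(\tilde f)$ lie in the $\frac1{4n}$-neighborhood of $\La(g)$, and the fibers of $k_{\tilde f}$ have diameter less than $1/n$. Then (ii) holds, and $f'_t\in\CG_n$ for $|t-t_1|\le\rho$.

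Now let $(\tilde f_t)$ be an arc close to $(f'_t)$, with first bifurcation $\tilde b$ and conjugacies $\tilde h_t$. Put $\tau=t_1-\rho$. We have $f'_t=f_t$ for $t\le\tau$, so $\tilde b>\tau$. The orbit $\gamma$ is hyperbolic for $f'_{t_1}$, with derivative $A(1)$, and its stable dimension differs from that of $\La_0$. So $\tilde b\le t_1<1$, and $\tilde f_{\tilde b}\in\CG_n$.

The map $\tilde f_\tau$ is $C^1$-close to $g$, so we may define, for $t\in[\tau,\tilde b]$,
$$H_t=\tilde h_\tau\circ k_{\tilde f_\tau}^{-1}\circ k_{\tilde f_t}:\La(\tilde f_t)\to\La(\tilde f_0).$$
For $t<\tilde b$, the maps $H_t\circ\tilde h_t^{-1}$ commute with $\tilde f_0$, depend continuously on $t$, and equal the identity at $t=\tau$. By expansivity they are all equal to the identity. Hence $k=H_{\tilde b}$ satisfies (iii). It differs from $k_{\tilde f_{\tilde b}}$ by a conjugacy, so it also satisfies (iv) and (v). Thus $(f'_t)\in\CO_n$.\qed

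\section{Expansion and contraction in the limit}\label{sec-unif}

\begin{proposition}\label{prop-unif}
Let $\CV\subset\CP_U$ be an open set on which $\|Df_t^{\pm1}\|$ is bounded and the stable dimension of $\La_0$ is constant. Assume that there are $\eps,\delta_0>0$ such that, for every arc in $\CV$ and every $t\in(0,b)$, all periodic orbits that are $\delta_0$-dense in $\La_t$ are $\eps$-stable. Then $\La^-$ is hyperbolic for a generic arc in $\CV$.
\end{proposition}

\subsection{Uniform estimates before the bifurcation}

Take $m_0$ and $\lambda$ from Lemma \ref{lem-mane}, and put $\kappa=-(\log\lambda)/m_0>0$. For a map $g$ and an invariant splitting $E\oplus F$, define
$$\alpha(x)=\frac1{m_0}\log\|Dg^{m_0}|E(x)\|,\qquad\beta(x)=\frac1{m_0}\log\|(Dg^{m_0}|F(x))^{-1}\|.$$
Cut an orbit segment into blocks of length $m_0$, in each of the $m_0$ possible ways, and take the average. This gives a uniform constant $C>0$ such that, for all $k\ge1$,
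\begin{equation}\label{eq-blocks}
\begin{aligned}
\log\|Dg^k|E(x)\|&\le C+\textstyle\sum_{j<k}\alpha(g^jx),\\
\log\|(Dg^k|F(x))^{-1}\|&\le C+\textstyle\sum_{j<k}\beta(g^jx).
\end{aligned}
\end{equation}

Consider an arc in $\CV$, a parameter $t\in(0,b)$, and the hyperbolic splitting of $\La_t$. Periodic measures are dense among the invariant measures on $\La_t$ \cite{Si}, and so are the fully supported measures. Hence each invariant measure is a limit of measures $\mu_\gamma$, with $\gamma$ being $\delta_0$-dense and of period tending to infinity. Summing the logarithm of the second inequality of Lemma \ref{lem-mane} over $x\in\gamma$ gives $\int\alpha\,d\mu_\gamma\le-\kappa+O(1/\pi)$, and similarly for $\beta$. Therefore, on $\La_t$ and for every invariant measure $\mu$,
\begin{equation}\label{eq-unif}
\alpha+\beta\le-\kappa,\qquad\int\alpha\,d\mu\le-\kappa,\qquad\int\beta\,d\mu\le-\kappa.
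\end{equation}

Fix an arc in $\CV$ and write $f=f_b$. The first inequality passes to the limit. So $\La^-$ has a dominated splitting $E\oplus F$, with $\alpha+\beta\le-\kappa$. It extends to the invariant sets, in a small neighborhood $V\subset U$ of $\La^-$, of the maps close to $f$. We call a periodic orbit $\gamma\subset V$ of such a map \emph{weak} if $\int\alpha\,d\mu_\gamma>-\kappa$ or $\int\beta\,d\mu_\gamma>-\kappa$.

By \eqref{eq-unif} and uniqueness of dominated splittings, an arc in $\CV$ has no weak orbit at a positive parameter before its first bifurcation. A weak hyperbolic orbit persists under perturbation. Consequently
\begin{equation}\label{eq-noweak}
f\text{ has no weak hyperbolic periodic orbit.}
\end{equation}

\subsection{Localizing the bifurcation}

For an open set $W\subset M$, let $\CV(W)$ be the interior of the set of arcs in $\CV$ for which the maximal invariant set of $f_b$ in $\overline U\setminus W$ is hyperbolic or empty.

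\begin{lemma}\label{lem-local}
Let $\mu$ be an ergodic measure of $f$ on $\La^-$ with $\int\alpha\,d\mu>-\kappa$. If $W$ contains the support of $\mu$, then the arc $(f_t)$ is in the closure of $\CV(W)$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem-closing} to a Birkhoff generic point of $\mu$. We obtain $\varphi$, arbitrarily $C^1$-close to the identity and compactly supported in $W$, such that $\varphi\circ f$ has a weak periodic orbit in $W$. After a further small perturbation this orbit is hyperbolic. The arc $f'_t=\varphi\circ f_t$ belongs to $\CV$. For some $t_1\in(0,b)$ close to $b$, the map $f'_{t_1}$ still has a weak hyperbolic orbit. So every arc close to $(f'_t)$ bifurcates no later than $t_1$.

For $t\le t_1$, an orbit of $f'_t$ in $\overline U\setminus W$ is an orbit of $f_t$, with the same derivative, and lies in the hyperbolic set $\La_t$. The maximal invariant set in $\overline U\setminus W$ is therefore hyperbolic for all $t\in[0,t_1]$. This persists for nearby arcs, and applies in particular at their first bifurcation. Hence $(f'_t)\in\CV(W)$.
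\end{proof}

Fix a countable basis of open sets of $M$, closed under finite unions. The boundary of an open set is nowhere dense. So a generic arc in $\CV$ lies on the boundary of none of the sets $\CV(W)$, for $W$ in this basis. From now on our arc has this property.

\subsection{One of the bundles is uniform}

Fix $m$ with $m\kappa\ge2C+8$. Define $\psi$ and $\psi'$ by \eqref{eq-psi}, with $G=f^m$ on $\La^-$ and with $G=f_t^m$ on $\La_t$. By \eqref{eq-blocks} we have $\psi+\psi'\le-8$. If $\nu$ is $G$-invariant, and $\mu$ is the average of its images under the first $m$ iterates of the map, then
\begin{equation}\label{eq-power}
\int\psi\,d\nu\le C+m\int\alpha\,d\mu.
\end{equation}

\begin{lemma}\label{lem-one}
On $\La^-$, either $E$ is uniformly contracted or $F$ is uniformly expanded.
\end{lemma}

\begin{proof}
Assume that $E$ is not uniformly contracted. By \eqref{eq-power}, a periodic orbit given by Lemma \ref{lem-liao} would be weak, contrary to \eqref{eq-noweak}. So there is a non-empty compact $G$-invariant set $K\subset\La^-$ containing no point at which all the Birkhoff sums of $\psi+3$ are non-positive.

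Every $G$-ergodic measure $\nu$ on $K$ satisfies $\int\psi\,d\nu\ge-3$. Otherwise the sums of $\psi+3$ at a generic point would tend to $-\infty$, and the iterate at which they are maximal would be a point of the excluded kind. By \eqref{eq-power}, every $f$-ergodic measure on $K_E=\bigcup_{j<m}f^j(K)$ satisfies
$$\int\alpha\,d\mu\ge-\frac{C+3}m>-\frac\kappa2.$$

Assume also that $F$ is not uniformly expanded. The same argument for $f^{-1}$ gives a non-empty compact invariant set $K_F\subset\La^-$ on which every ergodic measure satisfies $\int\beta\,d\mu>-\kappa/2$. Since $\alpha+\beta\le-\kappa$, the sets $K_E$ and $K_F$ are disjoint.

Take $W$ in the basis, containing $K_E$ and disjoint from $K_F$. By Lemma \ref{lem-local} the arc is in the closure of $\CV(W)$. It is not on the boundary, so it belongs to $\CV(W)$. Hence $K_F$ is hyperbolic for $f$. By the Anosov closing lemma, an ergodic measure on $K_F$ is approximated by hyperbolic periodic orbits close to $K_F$. These orbits are weak, which contradicts \eqref{eq-noweak}.
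\end{proof}

\subsection{The other bundle is uniform}

The following lemma, and its version for the inverse maps, finish the proof of Proposition \ref{prop-unif}. The argument is in the spirit of \cite[Theorem II.1]{Ma2} and \cite{BGY}. We include the shadowing step, a case of \cite{Ga}, because its constants have to be independent of $t$.

\begin{lemma}\label{lem-other}
If $F$ is uniformly expanded on $\La^-$, then $E$ is uniformly contracted on $\La^-$.
\end{lemma}

\begin{proof}
Increasing $m$, we may assume that $\psi'\le-2$ on $\La_t$ for all $t$ in some interval $[t_0,b)$. On these sets $E$, $F$ and $DG$ are uniformly continuous, uniformly in $t$, the angle between $E$ and $F$ is bounded below, and $|\psi+1|\le K_1$ for some $K_1$. By \eqref{eq-unif} and \eqref{eq-power},
\begin{equation}\label{eq-four}
\int\psi\,d\nu\le-4\quad\text{for every $G$-invariant measure $\nu$ on }\La_t.
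\end{equation}
Hence $D(x)=\sup_{k\ge0}\sum_{j<k}(\psi(G^jx)+1)$ is finite and attained, and
\begin{equation}\label{eq-D}
D(x)=\max\{0,\ \psi(x)+1+D(Gx)\}.
\end{equation}
Call $x$ \emph{good} if $D(x)=0$. The good points form a closed set, which meets every forward orbit.

\paragraph{Claim.} There is $L$, independent of $t\in[t_0,b)$, such that any $L$ consecutive points of a $G$-orbit in $\La_t$ include a good point.

\medskip
The claim gives $\sum_{j<k}\psi(G^jx)\le K_1L-k$ on $\La_t$ for all $k$. This passes to $\La^-$ and proves the lemma.

To prove the claim, let $\delta>0$ be small, independently of $t$. Partition $M$ into $N$ cells of diameter less than $\delta$, and take $L\ge K_1N$. If the claim fails for some $t$, then by density there is a periodic orbit with $L$ consecutive points that are not good. Its good points cut it into \emph{strings}, each going from one good point to the next. One string has length greater than $L$. If a string starts at $x$, then \eqref{eq-D} shows that the sum of $\psi+1$ along it equals $\psi(x)+1+D(Gx)\ge-K_1$.

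View each string as an edge from the cell of its initial point to the cell of its final point. These edges form a closed walk. So the long string belongs to a cycle with at most $N$ edges. This cycle is a periodic $\delta$-pseudo-orbit $(z_k)$ of $G$, of period at least $L$, on which the mean of $\psi$ is at least $-1-K_1N/L\ge-2$. Put $D_k=D(z_k)$. Both ends of each jump are good, so $D_k=\max\{0,\psi(z_k)+1+D_{k+1}\}$ for all $k$.

In the exponential charts at $z_k$ and $z_{k+1}$, write $G$ as
$$u\mapsto e_k+B_ku+R_k(u),\qquad R_k(0)=0.$$
Here $|e_k|\le\delta$, and $e_k=0$ unless $D_{k+1}=0$. The linear map $B_k$ is $DG(z_k)$ followed by isometries, close to the identity, from $E(Gz_k)$ to $E(z_{k+1})$ and from $F(Gz_k)$ to $F(z_{k+1})$. The Lipschitz constant of $R_k$ on a ball of radius $r_0$ tends to $0$ with $r_0$ and $\delta$, uniformly in $t$ and $k$.

Use the norm $\|u\|_k=e^{D_k}\max(|u^E|,|u^F|)$ at $z_k$. We have
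$$\psi(z_k)+1\le D_k-D_{k+1}\le\max\{0,\psi(z_k)+1\}.$$
Together with $\psi'\le-2$ and $\psi+\psi'\le-8$, this shows that in the new norms
$$\|B_k|E\|\le e^{-1},\qquad\|(B_k|F)^{-1}\|\le e^{-2}.$$
It also shows that the factors $e^{D_k}$ multiply the Lipschitz constant of $R_k$ by at most $e^{K_1}$. Finally $\|e_k\|_{k+1}=O(\delta)$, and $|u|\le2\|u\|_k$ because $D_k\ge0$.

Fix $r_0$ small, and then $\delta$ small. Solving forwards along $E$ and backwards along $F$, the contraction principle gives a periodic sequence with $u_{k+1}=e_k+B_ku_k+R_k(u_k)$ and $\|u_k\|_k=O(\delta)$. All constants are independent of $t$ and of the pseudo-orbit. This is a periodic orbit of $G$ at distance $O(\delta)$ from $(z_k)$. Its $f_t$-orbit stays in $U$, hence lies in $\La_t$. The mean of $\psi$ on it is at least $-3$, contradicting \eqref{eq-four}.
\end{proof}

\section{The generic first bifurcation}\label{sec-generic}

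\subsection{Proof of Theorem A}

Fix $n$, and consider an arc outside the closure of $\CO_n$. By Proposition \ref{prop-pert}, it has a neighborhood satisfying the hypothesis of Proposition \ref{prop-unif}, with $\delta_0=\frac1{4n}$ and some $\eps>0$. Countably many such neighborhoods cover $\CP_U\setminus\overline{\CO_n}$. Since $\partial\CO_n$ is nowhere dense, a generic arc either has $\La^-$ hyperbolic or belongs to every $\CO_n$. Consider an arc of the second kind, and let $k_n$ be the maps of Definition \ref{def-O}.

\paragraph{The conjugacy.} By (iii), the maps $k_n$ have a common restriction $k$ to $\La^-$. It is onto $\La_0$, since each $y\in\La_0$ is the image of any accumulation point of $h_t^{-1}(y)$. It is injective by (iv). If $x\in\La_b$, then $k_n(x)=k_n(x')$ for some $x'\in\La^-$, so $x$ is $1/n$-close to $\La^-$ for every $n$. Thus $\La_b=\La^-$, and $k$ is a conjugacy.

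\paragraph{The measures.} For infinitely many $n$, the splitting of Definition \ref{def-G} has the same dimensions and the same uniform bundle. It is then the same splitting, and we may suppose that $E$ is uniformly contracted. Since $\La_b$ is not hyperbolic, $F$ is not uniformly expanded. So there is an exceptional measure $\mu$, because a continuous invariant bundle along which all ergodic measures have only positive exponents is uniformly expanded \cite{Cao}. By (i), the smallest exponent of $\mu$ along $F$ is zero. By (ii), $\mu$ is the only exceptional measure and has full support. By (v), its entropy is zero.

\paragraph{The periodic points.} The set $\La_b$ is infinite, so $\mu$ is not periodic. Every periodic point in $\La_b$ is thus hyperbolic, with $E^s=E$ and $E^u=F$. Let $x\in W^s(p)\cap W^u(q)\cap\La_b$, with $p$ and $q$ periodic. The forward iterates of $T_xW^s(p)$ approach $E$, while by domination those of a vector outside $E(x)$ approach $F$. So $T_xW^s(p)=E(x)$. Likewise $T_xW^u(q)=F(x)$, and the intersection is transverse.\qed

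\subsection{The boundary of the Anosov diffeomorphisms}

We prove the Corollary. Take $U=M$. Then $\La^-=M$, and it is hyperbolic only if the arc stays in $\CA$. This gives the first assertion.

We now show that each $\CG_n$ is dense in $\partial\CA$. A map $f\in\partial\CA$ is not Anosov. Its chain recurrent set is $M$, since it is a limit of transitive maps. By the theorem of Aoki and Hayashi \cite{Ao,Ha}, a diffeomorphism whose periodic points are $C^1$-robustly all hyperbolic has a hyperbolic chain recurrent set. So $f$ is approximated by maps with a non-hyperbolic periodic orbit.

Choose $f_0\in\CA$ close to $f$. Then choose $f_1$ close to $f$, with a hyperbolic periodic orbit whose stable dimension differs from that of $f_0$. Join $f_0$ to $f_1$ by geodesic interpolation. Every nearby arc stays close to $f$ and leaves $\CA$. A generic one belongs to $\CO_n$, so its first bifurcation is a point of $\partial\CA\cap\CG_n$ close to $f$.

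Thus $\partial\CA\cap\CG_n$ is open and dense in $\partial\CA$. For maps in all these sets, the arguments above on the measures and the periodic points apply, apart from the statement on entropy.\qed

\section{A smooth model in dimension at least three}\label{sec-model}

The unstable leaves of a hyperbolic repeller fill an open set. If the repeller lies in a normally contracted surface, its leaves fill a piece of that surface. We make this piece touch a stable manifold, so that nothing ties the point of contact to a periodic leaf. The use of a continuum of leaves to obtain tangencies goes back to the examples of Smale and Williams \cite{Wi}. The control of the returns is modeled on the dissipative first tangencies of \cite{PT}. The notation of this section is independent of the previous ones.

\subsection{The initial map}

Let $g$ be a smooth diffeomorphism of $S^2$, isotopic to the identity, whose chain recurrent set consists of a Plykin repeller $\La$ and finitely many hyperbolic sinks \cite{Pl}. After passing to an iterate, $\La$ contains a boundary fixed point $p$ with positive eigenvalues. One unstable separatrix of $p$ lies in the basin of a sink. Let $L\ge2$ be a bound for $2\|Dg^{\pm1}\|$, and put $\nu=L^{-2}$.

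Embed $S^2\times\R^{d-2}$ in $M$, with coordinates $(z,y)$. Take a function equal to $|y|^2$ on $\{|y|\le2\}$, greater than $4$ elsewhere, and Morse outside $\{y=0\}$. Use a metric that is a product on $\{|y|\le2\}$. Compose a suitable time map of the negative gradient flow with $(z,y)\mapsto(g_{|y|}(z),y)$, where $g_a$ is an isotopy with $g_a=g$ for $a\le1$ and $g_a=\mathrm{id}$ for $a\ge3/2$. We obtain a diffeomorphism $T_*$ such that
$$T_*(z,y)=(g(z),\nu y)\quad\text{on }X=S^2\times\{|y|\le1\}.$$
Its chain recurrent set is hyperbolic, and outside $X$ it is finite.

Let $T$ be $C^2$-close to $T_*$. Its chain recurrent set is still hyperbolic, and we keep the names $\La$ and $p$ for the continuations. By normal hyperbolicity \cite{HPS}, the maximal invariant set of $T$ in $X$ is a $C^2$ sphere $S=\{y=Y(z)\}$. On $X$, the map $T$ multiplies the \emph{height} $|y-Y(z)|$ by at most $2\nu\le1/L$.

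Take coordinates $z=(u,s)$ at $p$ in which the local stable and unstable manifolds of $g$ are $\{u=0\}$ and $\{s=0\}$. The separatrix attracted to a sink is $\{s=0,\ u<0\}$. In a small box $R=\{|u|,|s|,|y|\le a\}$, the local stable manifold of $p$ for $T$ is a $C^2$ graph $u=\xi(s,y)$. We call $\delta=u-\xi(s,y)$ the \emph{depth}. Let $Z$ be the closed ball of radius $\rho$ centered at $w_*=(0,a/2,0)$. In what follows, $\rho$ is chosen small first, and then $T$ is taken close to $T_*$.

\begin{lemma}\label{lem-depth}
A point of $Z$ with $\delta\le0$ never returns to $Z$ under $T$. It converges to $p$ if $\delta=0$, and to a sink if $\delta<0$. If $w\in Z$ and $T^n(w)\in Z$ with $n\ge1$, then $\delta(w)\ge cL^{-n}$, where $c>0$ does not depend on $\rho$.
\end{lemma}

\begin{proof}
While an orbit stays in $R$, its depth keeps its sign and is multiplied by a factor between a constant greater than $1$ and $L$. The coordinates $s$ and $y$ contract. So an orbit starting in $Z$ cannot meet $Z$ again before leaving $R$, and it leaves $R$ only after $|\delta|$ has reached a definite size $c$. This gives the last assertion and the case $\delta=0$.

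If $\delta<0$, the orbit stays in $R$ for a long time, since $\rho$ is small. It then leaves $R$ near a fixed compact arc of the separatrix. The forward orbit of a neighborhood of this arc converges to a sink, and stays at a definite distance from $w_*$, which belongs to the repeller of $g$. This persists for $T$.
\end{proof}

\subsection{Definition of the map $f$}

Choose a closed disc $P_0\subset\{y=0,\ u<0\}$ inside the open unit ball of $\R^d$. Choose a smooth diffeomorphism $\Phi$, with compact support $B_0$ in that ball, such that:
\begin{itemize}
\item $B_0\cap\{y=0\}$ lies in the interior of $P_0$;
\item the maximum of $u\circ\Phi$ on $P_0$ is $0$, is attained at a single point, and is non-degenerate.
\end{itemize}
To obtain $\Phi$, take an arc that leaves the plane $\{y=0\}$ at the center of $P_0$ and runs in $\{y\ne0,\ u<0\}$ up to the hyperplane $\{u=0\}$. Then push a small piece of $P_0$ along it. This uses $d\ge3$.

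Put $\varphi(w)=w_*+\rho\,\Phi((w-w_*)/\rho)$, extended by the identity. Its support $B=w_*+\rho B_0$ lies in $Z$, and its Lipschitz constant does not depend on $\rho$. Every map $C^2$-close to $\varphi\circ T_*$ has the form
$$f=\varphi\circ T.$$
Let $P\subset Z$ be the part of $S$ lying over the disc $w_*+\rho P_0$. Then $S\cap B\subset P$, and $\delta<0$ on $P$. By Lemma \ref{lem-depth}, backward $T$-orbits of points of $P$ do not return to $B$. Put
$$\Sigma=\varphi(P),\qquad\Delta(f)=\max_\Sigma\delta.$$
This maximum is non-degenerate and is attained at a single point $q$, in the interior of $B$.

\subsection{Orbits through the perturbed region}

\begin{lemma}\label{lem-first}
If $\Delta(f)\le0$, every complete $f$-orbit contained in $X$ meets $B$ at most once, and does so at a point of $\Sigma$.
\end{lemma}

\begin{proof}
Let $w$ and $w'=\varphi(T^nw)$ be consecutive visits to $B$. By Lemma \ref{lem-depth}, $\delta(w)\ge cL^{-n}>0$. Since $\delta(w)\le2\rho$, the time $n$ is large when $\rho$ is small. The height of $T^nw\in B$ is at most $2\rho L^{-n}$, so its vertical projection $w''$ on $S$ belongs to $P$. As $\delta(\varphi(w''))\le0$, we get
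$$\delta(w')\le C\rho L^{-n}\le\frac{C\rho}{c}\,\delta(w)\le\frac12\delta(w),$$
where $C$ does not depend on $\rho$.

If there were infinitely many visits in the past, their depths would be positive and would double at each step backwards, which is impossible. So there is a first visit $\varphi(w_0)$. The backward $T$-orbit of $w_0$ stays in $X$, so $w_0\in S\cap B\subset P$. The first visit is therefore in $\Sigma$ and has depth at most $0$. By Lemma \ref{lem-depth} it is also the last.
\end{proof}

\paragraph{The case $\Delta(f)<0$.} The region $X$ is trapping, so a chain recurrent point of $B$ has its whole orbit in $X$. By the two lemmas, it is attracted to a sink outside $B$, which is impossible. The chain recurrent set of $f$ therefore avoids $B$. It is then chain recurrent for $T$, and $f=T$ near it. So it is hyperbolic, that is, $f$ satisfies Axiom A and has no cycles.

\paragraph{The case $\Delta(f)=0$.} No periodic orbit meets $B$, so all periodic points are hyperbolic. The point $\varphi^{-1}(q)\in S$ is not a sink of $T$. It therefore lies on an unstable leaf of $\La$, which is a $C^2$ curve in $S$. Near $q$, the corresponding leaf for $f$ is a curve in $\Sigma$, and the hypersurface $\{\delta=0\}$ is part of $W^s(p)$. Since the maximum of $\delta|\Sigma$ is non-degenerate, they have a quadratic tangency at $q$.

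The iterates of a curve through $q$ transverse to $W^s(p)$ accumulate on $W^u(p)$. Hence they accumulate on every unstable leaf of $\La$, and in particular on $q$. So $q$ is non-wandering. The tangent vector at $q$ is contracted in both time directions, so $f$ does not satisfy Axiom A.

\subsection{The open set of arcs}

Let $\psi$ be $C^2$-close to the identity and supported in a small neighborhood of $q$. Forward orbits of $\{\delta=0\}\cap Z$ and backward orbits of $P$ do not return to $B$. Consequently:
\begin{equation}\label{eq-move}
\begin{array}{c}
\text{replacing $f$ by $\psi\circ f$ leaves $\delta$ unchanged on $B$, and replaces}\\
\text{$\Sigma$ and its unstable leaves by their images under $\psi$.}
\end{array}
\end{equation}

Along a $C^2$ arc, the surfaces $\Sigma_t$ and the functions $\delta_t$ are $C^2$ jointly in $t$ and in the point, and depend continuously on the arc \cite{HPS}. Hence $\Delta(f_t)$ is $C^1$ in $t$. Let $\CU$ be the open set of $C^r$ arcs that stay close to $\varphi\circ T_*$ and satisfy
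$$\Delta(f_0)<0<\Delta(f_1),\qquad\frac{d}{dt}\Delta(f_t)>0.$$
It is non-empty by \eqref{eq-move}: compose $\varphi\circ T_*$ with maps that translate a neighborhood of $q$ slowly in the $u$ direction. The zero $b$ of $\Delta(f_t)$ depends continuously on the arc, and items 1 and 2 of Theorem B hold.

It remains to prove that $f_b$ is generically Kupka-Smale. Consider an orbit in $W^u(p_1)\cap W^s(p_2)$, with $p_1$ and $p_2$ periodic. The intersection is transverse if $p_2$ is a sink. If $p_1\in\La$ and $p_2$ is not a sink, the orbit stays in $X$ and $p_2\in\La$. Either it avoids $B$, and then lies in $\La$, where the intersection is transverse; or it is the orbit of $q$, by Lemma \ref{lem-first}. Two cases are left.

\paragraph{The case $p_1\notin X$.} Transversality at $t=b$ of given compact pieces of $W^u(p_1)$ and $W^s(p_2)$ is an open condition on the arc. It is dense, by the usual Kupka-Smale perturbation near a fundamental domain of $W^u(p_1)$. This perturbation can be supported outside $X$ and applied for all $t$, so it does not change $b$.

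\paragraph{The orbit of $q$.} Fix a periodic point of $\La$ and a compact arc of its unstable manifold for $T_t$. Let $\Gamma_t\subset\Sigma_t$ be the image under $\varphi$ of the part of this arc lying in $P$. At $t=b$, the condition $q\notin\Gamma_b$ is open. We show that it is dense.

Assume $q\in\Gamma_b$. After enlarging the arc, the sets $\Gamma_t$ form a $C^1$ family of curves near $q$. Choose a smooth vector field $V$, supported near $q$, whose $1$-jet at $q$ is that of a $C^1$ field tangent to $\Sigma_b$, and with $V(q)$ not tangent to $\Gamma_b$. Let $\psi_v$ be its flow. By \eqref{eq-move}, the tangency of the arc $(\psi_v\circ f_t)_t$ occurs at the parameter $t$ and the point $\psi_v(w)$, where $w\in\Sigma_t$ and
$$\delta_t(\psi_v(w))=0,\qquad d\big((\delta_t\circ\psi_v)|\Sigma_t\big)(w)=0.$$
These equations are $C^1$. At $v=0$ their derivative in $(t,w)$ is invertible, because $\frac d{dt}\Delta>0$ and the maximum is non-degenerate. So they have a $C^1$ solution $(t(v),w(v))$.

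The derivative of the equations in $v$ depends only on the $1$-jet of $V$ at $q$. For a field tangent to $\Sigma_b$, the solution would be $t=b$, $w=\psi_{-v}(q)$. Hence $t'(0)=0$ and $w'(0)=-V(q)$. It follows that $w(v)\notin\Gamma_{t(v)}$ for small $v\ne0$, which by \eqref{eq-move} is the required condition for the perturbed arc.

\medskip
There are countably many conditions in the two cases. So for a generic arc in $\CU$, the point $q$ lies on no periodic unstable leaf and $f_b$ is Kupka-Smale. This proves Theorem B.\qed

\section{Final remarks}

\subsection{Internal bifurcations of horseshoes}

In both alternatives of Theorem A, the set $\La^-$ has a dominated splitting and all its periodic points are hyperbolic. So in a generic arc of $\CP_U$, no periodic orbit of the hyperbolic set becomes non-hyperbolic at the first bifurcation, and no tangency appears inside $\La^-$. In particular, first bifurcations by an internal tangency, quadratic as in \cite{Ri} or cubic as in \cite{LR}, are exceptional in the $C^1$ topology.

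\subsection{The role of regularity}

On surfaces, the second alternative of Theorem A never occurs when $f_b$ is $C^2$. Indeed, Pujals and Sambarino \cite{PS} proved the following for $C^2$ surface diffeomorphisms. A compact invariant subset of the non-wandering set, with a dominated splitting and whose periodic points are all hyperbolic saddles, is the union of a hyperbolic set and finitely many periodic circles carrying irrational rotations. Item 1 excludes such circles, because a hyperbolic set is expansive. A smooth Kupka-Smale diffeomorphism at the boundary of the Anosov systems of the two-torus must therefore lack a dominated splitting, whereas the $C^1$-generic point of that boundary has one.

\end{document}
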